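\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\U}{\mathbf{U}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\artanh}{artanh}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{lemmaA}{Lemma A}
\newtheorem*{lemmaB}{Lemma B}

\title{The value of Goldberg's constant $A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the numbers of zeros and $1$-points of a function holomorphic
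in the unit disk are finite, positive and different. We find the sharp lower
bound for the largest modulus of these points, and all extremal functions.
This proves a conjecture of Bergweiler and Eremenko and completes the
determination of the constants introduced by Goldberg in 1973. We also solve
a related problem of Eremenko on functions with two zeros and one $1$-point.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $F_2(N_0,N_1)$ be the class of functions holomorphic in the unit
disk~$\U$ which have $N_0$ zeros and $N_1$ $1$-points, counted with
multiplicity. Let $F_2$ be the union of these classes over all pairs of
distinct positive integers $N_0,N_1$. Put
$$\rho(f)=\max\{|z|:f(z)\in\{0,1\}\}
\quad\text{and}\quad
A_2=\inf_{f\in F_2}\rho(f).$$
The problem of finding $A_2$ goes back to Gorin and Goldberg~\cite{Goldberg}.
Goldberg defined similar constants $A_0,A_1,A_3,A_4$ for functions in a ring,
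meromorphic functions, rational functions and polynomials, and showed that
$$0<A_0=A_1=A_3<A_2=A_4.$$
These constants also give obstructions to the simultaneous stabilization
of linear systems; see~\cite{E1}.

Building on the work of Jenkins~\cite{J1}, Bergweiler and Eremenko~\cite{BE}
proved that $A_0=\exp(-\pi^2/\log(3+2\sqrt2))$. For $A_2$ only estimates have
been available. Goldberg had $0.0000038<A_2<0.0319$. The lower bound was
raised to $10^{-5}$ by Blondel, Rupp and Shapiro~\cite{BRS} and to $0.0012$
by Batra~\cite{Batra}. The best result known to us is that of~\cite{BE}:
$$0.00587<A_2\leq\mu\approx0.02529.$$

The constant $\mu$ is defined as follows. The fundamental group of
$\Omega=\C\setminus\{0,1\}$ is freely generated by simple positive loops $A$
and $B$ around $0$ and~$1$. The covering surface of $\Omega$ which corresponds
to the subgroup $\langle A^2,B\rangle$ is conformally equivalent to
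$\U\setminus\{-\mu,\mu\}$ for a unique $\mu\in(0,1)$. The covering map extends
to a real function $h\in F_2(2,1)$ with a double zero at $-\mu$ and a simple
$1$-point at~$\mu$. Bergweiler and Eremenko conjectured that $A_2=\mu$, and
they proved that $h$ is extremal in a smaller class
\cite[Theorem~1.5]{BE}.

\begin{theoremA}
Let $f\in F_2(N_0,N_1)$ with $N_0>N_1>0$. Suppose that each of the sets
$f^{-1}(0)$ and $f^{-1}(1)$ consists of one point. Then $\rho(f)\geq\mu$, and
equality implies that $f(z)=h(e^{i\theta}z)$ for some $\theta\in\R$.
\end{theoremA}

We prove their conjecture.

\begin{theorem}\label{main}
We have
$$A_2=A_4=\mu.$$
The only functions $f\in F_2$ with $\rho(f)=\mu$ are $h(e^{i\theta}z)$ and
$1-h(e^{i\theta}z)$, where $\theta\in\R$.
\end{theorem}

Already the case of three simple points was left open in~\cite{BE}.
For three points we obtain a stronger result. It answers a question of
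Eremenko \cite[Problems 1a and 2a]{E2}, who states it with the roles of $0$
and $1$ interchanged.

\begin{theorem}\label{three}
Let $f\in F_2(2,1)$ have the zeros $a_1,a_2$ and the $1$-point~$b$. Then
$$\max_{j=1,2}\left|\frac{a_j-b}{1-\overline{b}a_j}\right|
\geq\frac{2\mu}{1+\mu^2}\approx0.05055.$$
Equality holds if and only if $f=h\circ\phi$ with an automorphism $\phi$
of~$\U$.
\end{theorem}

The Belgian Chocolate Problem concerns real functions with three simple
points in the special position $0,\pm it$. It was solved recently by Liu and
by Ji, Wang and Yu; see~\cite{JWY} for both solutions. The proof in~\cite{JWY}
uses the real symmetry to pass to a half-disk. No symmetry is available in
Theorems~\ref{main} and~\ref{three}, and our method is different.

We show that an extremal function satisfies the hypothesis of Theorem~A.
Moving its critical values by a quasiconformal deformation, in the classical
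manner of Teichm\"uller and Schiffer, we find in section~\ref{variation}
a quadratic differential $q\,dz^2$ for which
$$\Phi=\frac{qf(1-f)}{f'}$$
is holomorphic in~$\U$. If $f$ has only one $1$-point, a count of the critical
points, made in section~\ref{rings}, shows that $\Phi$ has no zeros. This
forces all zeros of $f$ to lie on the circle $|z|=\rho(f)$, at points where
$z\Phi(z)>0$. Landau's theorem implies that $\arg(z\Phi(z))$ is monotone on
this circle, so there is only one such point. The case $(N_0,N_1)=(3,2)$
needs a separate argument, given in section~\ref{three-two}. The proofs of
the theorems are completed in sections~\ref{proof1} and~\ref{proof2}.

The passage from a ring to a closed geodesic in $\Omega$ is due to
Jenkins~\cite{J1}. The use of Dubinin's theorem and the reduction to a short
list of homotopy classes are taken from \cite[section~5]{BE}.

The value $0.0252896$ was computed for $\mu$ in \cite[Theorem~1.4]{BE}.
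We use only that
\begin{equation}\label{r0}
\mu<r_0:=0.0253 .
\end{equation}
All other numerical inequalities below are evaluations of explicit
expressions.

\section{Preliminaries}\label{prelim}

Hyperbolic metrics have curvature $-1$, and $\lambda_D$ denotes the density
of the hyperbolic metric of a region~$D$. Let $\HH$ be the upper half-plane
and $\Lambda:\HH\to\Omega$ the modular function, with the values $0,1,\infty$
at the cusps $\infty,0,1$. Its covering group is $\Gamma(2)$, and the loops
$A$ and $B$ correspond to
$$A=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
B=\begin{pmatrix}1&0\\-2&1\end{pmatrix}.$$

A closed curve in $\Omega$ has {\em type} $(N_0,N_1)$ if its indices about $0$
and $1$ are $N_0$ and~$N_1$. Its homology class is then
$N_0[0]+N_1[1]+0[\infty]$. Here $[p]$ is the class of a small positive loop
around~$p$, and the coefficients are determined up to a common summand. The
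{\em trace} of the curve is $|\tr T|$, where $T$ is a corresponding element of
$\Gamma(2)$. If $N_0>N_1>0$, then $T$ is hyperbolic, and the curve is freely
homotopic to a closed geodesic whose length $\ell$ satisfies
$|\tr T|=2\cosh(\ell/2)$. The {\em rotation number} of a smooth closed curve
with non-vanishing tangent is the index of its tangent vector about~$0$.

Apart from the last assertion, the following lemma is essentially contained
in the proof of \cite[Corollary~5.1]{BE}.

\begin{lemma}\label{words}
Let $\gamma$ be a closed geodesic in $\Omega$ of type $(N_0,N_1)$, where
$N_0>N_1>0$, whose trace is at most~$14$. Then its type and trace are given by
one of the columns of the table
$$\begin{array}{c|ccccc}
\text{type}&(2,1)&(3,1)&(3,2)&(4,1)&(4,3)\\ \hline
\text{trace}&6&10&10&14&14
\end{array}$$
and $\gamma$ is determined by its type. The rotation number of $\gamma$
is~$N_0$.
\end{lemma}

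\begin{proof}
The real line cuts $\Omega$ into two ideal triangles, and it cuts $\gamma$ into
simple arcs. Each arc separates one vertex of its triangle from the other two.
We write $L$ or $R$ according as this vertex lies to the left or to the right
of the arc. This gives a cyclic word containing both letters. With
$$L=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
R=\begin{pmatrix}1&0\\1&1\end{pmatrix},$$
the word is conjugate in $PSL(2,\Z)$ to the element of $\Gamma(2)$
corresponding to $\gamma$; see~\cite{Series}. In particular, it is congruent
to the identity modulo~$2$.

A word with at least three blocks $L^iR^j$ has trace at least
$\tr(LR)^3=18$. For two blocks we have
$$\tr(L^iR^jL^kR^l)=2+(i+k)(j+l)+ijkl.$$
Here the congruence requires that all exponents be even, or that they be
alternately odd and even. So the trace exceeds $14$ unless the word is
$(LR^2)^2$ or $(L^2R)^2$. The matrices $LR^2$ and $L^2R$ induce automorphisms of
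$\Omega$ which interchange two punctures. In these two cases the homology class
of $\gamma$ would be invariant under such an automorphism. This is impossible,
because $N_0,N_1,0$ are distinct.

Thus there is one block, and the word is $L^{2a}R^{2b}$, with trace $4ab+2$ and
$ab\leq3$. The geodesic makes $a$ positive turns about a puncture $p$ and then
$b$ negative turns about another puncture~$p'$. Its homology class is
$a[p]-b[p']$. Since $N_0>N_1>0$, we conclude that $p=0$, $p'=\infty$, $N_0=a+b$
and $N_1=b$. This gives the table and determines~$\gamma$.

Finally, $\gamma$ consists of $2N_0$ simple arcs. They run alternately from the
positive to the negative real axis in the upper half-plane, and back in the
lower half-plane. Close each arc by a real segment, apply the theorem on
turning tangents, and add. The angles at the crossings cancel, and the total
turning of $\gamma$ is $2\pi N_0$.
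\end{proof}

We need two more known results. The first one combines a theorem of
Dubinin~\cite{Dubinin} with an estimate for the Gr\"otzsch ring; see the proof
of \cite[Theorem~1.3]{BE}.

\begin{lemmaA}
Let $0<r<1$ and let $K\neq\{0\}$ be a union of at most $n$ segments joining $0$
to points of the disk $|z|\leq r$. Then $\U\setminus K$ is conformally
equivalent to a ring $r'<|z|<1$ with
$$r'\leq r\left(1+\sqrt{1-r^{2n}}\right)^{-2/n}.$$
\end{lemmaA}

The second one is the sharp form of Landau's theorem \cite{Hempel,J2}.

\begin{lemmaB}
With $K_0=\Gamma(1/4)^4/(4\pi^2)<4.38$ we have
$$\lambda_\Omega(w)\geq\frac{1}{|w|\left(\big|\log|w|\big|+K_0\right)},
\qquad w\in\Omega.$$
\end{lemmaB}

\section{Holomorphic maps of a ring}\label{rings}

Let $\A=\{z:r'<|z|<1\}$ with $r'>0$, and put $W=\log(1/r')$ and $s=\sqrt{r'}$.
Let $g:\A\to\Omega$ be holomorphic, and suppose that the curve
$g(se^{i\theta})$ has type $(N_0,N_1)$ with $N_0>N_1>0$. We write
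$g=\Lambda\circ\tau$. Continuation along the circle $|z|=s$ replaces $\tau$ by
$T\tau$, where $T\in\Gamma(2)$ is hyperbolic. Map $\HH$ conformally onto the strip
$0<\Ima S<\pi$ so that $T$ becomes $S\mapsto S+\ell$, with $\ell>0$. Then $\tau$
becomes a multivalued function
$$S=x+i\alpha=-i\kappa\log z+\sum_{m\in\Z}c_mz^m,\qquad
\kappa=\frac{\ell}{2\pi},\quad 0<\alpha<\pi.$$
The subscript $\theta$ will denote differentiation with respect to $\arg z$.
The number
$$\Delta=\pi-\kappa W$$
measures how far $g$ is from a covering.

\begin{lemma}\label{near}
We have $\Delta\geq0$, that is,
\begin{equation}\label{trace}
|\tr T|\leq2\cosh(\pi^2/W).
\end{equation}
If $r'=r_0$, then on the circle $|z|=s$
\begin{equation}\label{S}
|S_\theta-\kappa|\leq0.462\,\Delta,\qquad
\left|\alpha-\frac\pi2\right|\leq0.889\,\Delta,\qquad
|S_\theta|\leq\frac{\pi}{W}\sin\alpha .
\end{equation}
\end{lemma}

\begin{proof}
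Put $b=\Ima c_0$. On the circle $|z|=t$ the function $\alpha$ has the mean value
$b+\kappa\log(1/t)$, and for $m\geq1$ its $m$-th Fourier coefficient is
$(c_mt^m-\overline{c_{-m}}t^{-m})/(2i)$. The Fourier coefficients of a positive
function are bounded by its mean value. We apply this to $\alpha$ as $t\to1$
and to $\pi-\alpha$ as $t\to s^2$. We obtain $0\leq b\leq\Delta$ and
$$|c_m|-|c_{-m}|\leq2b,\qquad
|c_{-m}|s^{-2m}-|c_m|s^{2m}\leq2(\Delta-b).$$
Adding these inequalities gives
$$|c_m|s^m+|c_{-m}|s^{-m}\leq\frac{2\Delta}{s^{-m}-s^m}
\leq\frac{2\Delta s^m}{1-s^2}.$$
The mean value of $\alpha-\pi/2$ on $|z|=s$ is $b-\Delta/2$. So on this circle
$$|S_\theta-\kappa|\leq\frac{2s\Delta}{(1-s)^2(1-s^2)},\qquad
\left|\alpha-\frac\pi2\right|\leq\frac\Delta2+\frac{2s\Delta}{(1-s)(1-s^2)}.$$
With $s=\sqrt{r_0}=0.159059\ldots$ these are the first two estimates
in~\eqref{S}. The third one is the Schwarz Lemma, since $S$, as a function of
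$\log z$, maps a strip of width $W$ into a strip of width~$\pi$.
\end{proof}

For $r'=r_0$ we have $W=3.67695\ldots$, and the right side of \eqref{trace} is
less than~$15$. So Lemma~\ref{words} applies. The three possible traces give
\begin{equation}\label{table}
\begin{array}{c|ccc}
|\tr T|&6&10&14\\ \hline
\kappa>&0.561&0.7297&0.838\\
\Delta<&1.079&0.4586&0.060
\end{array}
\end{equation}
In each case $0.462\,\Delta<\kappa$. Hence
\begin{equation}\label{mono}
x_\theta>0\quad\text{for } |z|=s.
\end{equation}

\begin{corollary}\label{count}
Let $f\in F_2(N_0,N_1)$ with $N_0>N_1>0$. Suppose that $f^{-1}(\{0,1\})$ is
contained in a continuum $K\subset\U$ such that $\U\setminus K$ is conformally
equivalent to a ring $r'<|z|<1$ with $r'\leq r_0$. Then $(N_0,N_1)$ is one of the
five types in Lemma~\ref{words}, and $f$ has at least $N_0-1$ critical points,
counted with multiplicity.
\end{corollary}

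\begin{proof}
There is a univalent map $\phi$ of the ring $r_0<|z|<1$ into $\U\setminus K$ which
sends the circle $|z|=\sqrt{r_0}$ to a positively oriented Jordan curve $\sigma$
surrounding~$K$. We apply the preceding results to $g=f\circ\phi$. This gives
the first assertion. By \eqref{mono}, the curves
$$\theta\mapsto(1-t)S(se^{i\theta})+t(\kappa\theta+i\pi/2),\qquad0\leq t\leq1,$$
have non-vanishing tangent. They project to closed curves in $\Omega$, namely
to $f(\sigma)$ for $t=0$ and to the geodesic for $t=1$. Therefore $f(\sigma)$ has
rotation number~$N_0$. As $\sigma$ has rotation number $1$, the argument
principle shows that $f'$ has $N_0-1$ zeros inside~$\sigma$.
\end{proof}

\section{Variation of an extremal function}\label{variation}

Let $\G=\{f\in F_2(2,1):f(0)=1\}$. We call a function {\em extremal} if it
minimizes $\rho$ either in $F_2$ or in~$\G$. The functions $h(z)$ and
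$h((z+\mu)/(1+\mu z))$ show that
\begin{equation}\label{upper}
\inf_{F_2}\rho\leq\mu<r_0,\qquad
\inf_{\G}\rho\leq\frac{2\mu}{1+\mu^2}<r_1:=0.051 .
\end{equation}

Extremal functions exist in both classes, by the argument of
Goldberg~\cite{Goldberg}. Indeed, a minimizing sequence is normal in
$r_1<|z|<1$. Each of its members maps the circle $|z|=1/2$ onto a curve which
meets the three intervals $(-\infty,0)$, $(0,1)$ and $(1,\infty)$. So no limit
function is constant or identically~$\infty$. By the maximum principle a
subsequence converges in $\U$, and by Hurwitz's theorem its limit is extremal.

\begin{lemma}\label{var}
Let $f$ be extremal, let $r=\rho(f)$, and let $a_1,\ldots,a_n$ be the distinct
zeros and $1$-points of $f$ on the circle $|z|=r$. Then there exist
$t_j\geq0$ with $\sum t_j=1$ such that, with
$$q=\sum_{j=1}^nt_jq_j,\qquad
q_j(z)=\frac{1-r^2}{z(z-a_j)(1-\overline{a_j}z)},$$
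the function $\Phi=qf(1-f)/f'$ is holomorphic in~$\U$.
\end{lemma}

\begin{proof}
Put $Z=f^{-1}(\{0,1\})$. Consider the vector space of smooth functions $u$
which have compact support in $\U\setminus Z$ and are holomorphic near each
critical point of~$f$. For small real $\varepsilon$, the function
$f+\varepsilon u$ has the same zeros and $1$-points as $f$, and it coincides with
$f$ near these points. Its Beltrami coefficient is
$\varepsilon\nu+O(\varepsilon^2)$ in $L^\infty$, where $\nu=u_{\overline z}/f'$ is
smooth and has compact support. Let $\psi_\varepsilon$ be the quasiconformal
self-map of $\U$ which has the same Beltrami coefficient and fixes $0$ and~$1$.
Then $(f+\varepsilon u)\circ\psi_\varepsilon^{-1}$ is holomorphic and belongs to
the class in which $f$ is extremal. Its zeros and $1$-points form the set
$\psi_\varepsilon(Z)$.

By \cite[Chapter~V]{Ahlfors} we have
$\psi_\varepsilon(z)=z+\varepsilon v(z)+o(\varepsilon)$, where
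$v_{\overline z}=\nu$, $v(0)=0$, and $\Rea(v(z)/z)=0$ for $|z|=1$. The function
$q_j$ has the residue $1/a_j$ at~$a_j$, so the Cauchy--Green formula gives
$$\iint_\U\nu q_j\,dx\,dy
=\frac12\int_{|z|=1}\frac{v(z)}{z}\,z^2q_j(z)\,d\theta-\pi\frac{v(a_j)}{a_j}.$$
Since $z^2q_j(z)>0$ for $|z|=1$, it follows that
\begin{equation}\label{deriv}
\left.\frac{d}{d\varepsilon}\right|_{\varepsilon=0}\log|\psi_\varepsilon(a_j)|
=-\frac1\pi\Rea\iint_\U\nu q_j\,dx\,dy .
\end{equation}
If $f$ is extremal in $F_2$, we may also follow $\psi_\varepsilon$ by the
automorphism $(z+\varepsilon b)/(1+\varepsilon\overline bz)$, with any $b\in\C$.
This adds $(1-r^2)\Rea(b/a_j)$ to \eqref{deriv}. If $f$ is extremal in $\G$, we
take $b=0$.

The vectors of the $n$ derivatives obtained in this way form a linear subspace
of~$\R^n$. As $f$ is extremal, this subspace contains no vector all of whose
coordinates are negative. Hence it is orthogonal to a vector $(t_j)$ with
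$t_j\geq0$ and $\sum t_j=1$. Replacing $u$ by $iu$, we conclude that
\begin{equation}\label{orth}
\iint_\U u_{\overline z}\,\frac{q}{f'}\,dx\,dy=0
\end{equation}
for all our functions~$u$. In the case of $F_2$ we also obtain
$\sum t_j/a_j=0$, so that $q$ has no pole at~$0$. In the case of $\G$ we have
$0\in Z$. So in both cases the poles of $q$ in $\U$ are simple and belong
to~$Z$. As $f(1-f)/f'$ has simple zeros at the points of $Z$, the function
$\Phi$ is holomorphic there.

Let $z_0\notin Z$ be a critical point of~$f$. Take $u=\chi P$ in \eqref{orth},
where $P$ is a polynomial and $\chi$ is a cut-off function which equals $1$ near
$z_0$ and is supported in a small disk about~$z_0$. We find that
$\Res_{z_0}(Pq/f')=0$ for every~$P$. Thus $q/f'$ is holomorphic at~$z_0$.
\end{proof}

We keep the notation of Lemma~\ref{var}. From
$$z^2q_j(z)=\frac{1}{1-a_j/z}+\frac{1}{1-\overline{a_j}z}-1$$
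we obtain
\begin{equation}\label{pos}
\Rea\left(z^2q(z)\right)\geq\frac{|z|}{|z|+r}+\frac{1}{1+r|z|}-1>0,
\qquad r<|z|<1 .
\end{equation}
So $q$ has no zeros in this ring, and Lemma~\ref{var} has the following
consequence.

\begin{corollary}\label{inside}
All critical points of an extremal function $f$ lie in the disk
$|z|\leq\rho(f)$.
\end{corollary}

\begin{lemma}\label{bound}
Let $f$ be an extremal function with $N_1=1$. Then $\Phi$ has no zeros
in~$\U$. All zeros and $1$-points of $f$ are poles of $q$, and
$$|\Phi(z)|>\frac{1}{4200}\quad\text{for }|z|\leq\frac45 .$$
\end{lemma}

\begin{proof}
Corollary~\ref{count} applies to~$f$. If $f$ is extremal in $F_2$, we take
$K=\{|z|\leq r_0\}$. If $f$ is extremal in $\G$, we take for $K$ the union of the
segments from $0$ to the zeros of~$f$. By Lemma~A and \eqref{upper} we then have
$$r'\leq\frac{r}{1+\sqrt{1-r^4}}\leq\frac{r}{1+\sqrt{1-r^2}}\leq\mu<r_0 .$$
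Thus the number $p$ of critical points of $f$ satisfies $p\geq N_0-1$.

On a circle $|z|=t$ with $r<t<1$, the function $q$ has index $-2$ by
\eqref{pos}, and $f(1-f)/f'$ has index $N_0+1-p$. So $\Phi$ has
$N_0-1-p\leq0$ zeros in $|z|<t$. This proves the first assertion. The second
one follows, because $f(1-f)/f'$ vanishes at the zeros and $1$-points of~$f$.

For the estimate, let $\A=\{r_1<|z|<1\}$ and $W_1=\log(1/r_1)=2.9759\ldots$.
The function $w=f/(f-1)$ maps $\A$ into $\Omega$, and $w'/w=f'/(f(1-f))$.
By Lemma~B and the Schwarz Lemma,
\begin{equation}\label{landau}
\left|\frac{w'}{w}\right|\leq\lambda_\A\cdot\left(\big|\log|w|\big|+K_0\right).
\end{equation}
Hence $\log(|\log|w||+K_0)$ has Lipschitz constant $1$ in the hyperbolic metric
of~$\A$. The image of the circle $|z|=\sqrt{r_1}$ under $f$ winds about both
$0$ and~$1$. So this circle contains a point where $\Rea f=1/2$, that is,
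$|w|=1$. The hyperbolic length of the circle is $2\pi^2/W_1$.

Put $\eta=\pi\log(5/4)/(2W_1)=0.11778\ldots$. A point $z$ with $|z|=4/5$ has
distance $\log\cot\eta$ from this circle, and
$\lambda_\A(z)=5\pi/(4W_1\sin2\eta)$. Thus \eqref{landau} gives
$$\left|\frac{w'(z)}{w(z)}\right|\leq
\frac{5\pi}{4W_1\sin2\eta}\,K_0\,e^{\pi^2/W_1}\cot\eta
=\frac{5\pi K_0e^{\pi^2/W_1}}{8W_1\sin^2\eta}<5800 .$$
By \eqref{pos} we have $|z^2q(z)|>0.9$, so $|q(z)|>1.4$. Therefore
$|\Phi(z)|>1.4/5800>1/4200$ for $|z|=4/5$, and the minimum principle completes
the proof.
\end{proof}

In the situation of Lemma~\ref{bound}, the function
$$E=\log(4200\,\Phi)$$
is holomorphic and has positive real part in $|z|<4/5$. Put $y=5r/4$.
The Herglotz representation yields
$\Rea E(0)\leq\Rea E(a_j)(1+y)/(1-y)$ for each~$j$. It then yields, for
$|z|\leq r$,
\begin{equation}\label{herglotz}
r|E'(z)|\leq\frac{2y(1+y)}{(1-y)^3}\Rea E(a_j),\qquad
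r^2|E''(z)|\leq\frac{4y^2(1+y)}{(1-y)^4}\Rea E(a_j).
\end{equation}
If $m_j$ is the multiplicity of $f$ at $a_j$, then a comparison of residues
shows that
\begin{equation}\label{values}
a_j\Phi(a_j)=\begin{cases}
\phantom{-}t_j/m_j&\text{if }f(a_j)=0,\\
-t_j/m_j&\text{if }f(a_j)=1.
\end{cases}
\end{equation}

\section{Functions with three zeros and two $1$-points}\label{three-two}

The following lemma will show that no extremal function belongs to
$F_2(3,2)$.

\begin{lemma}\label{outside}
If $f\in F_2(3,2)$ and $\rho(f)<r_0$, then $f$ has a critical point in the ring
$r_0<|z|<1$.
\end{lemma}

\begin{proof}
We use the notation of section~\ref{rings}, with $g=f$ and $r'=r_0=s^2$. Put
$$G(z)=\frac{zf'(z)}{f(z)-1},\qquad
I=\frac{1}{2\pi}\int_0^{2\pi}|G(se^{i\theta})|^2\,d\theta .$$
We shall prove that
\begin{equation}\label{I}
I<42.2 .
\end{equation}

Let us first deduce the lemma from~\eqref{I}. If $w_1,w_2$ are the $1$-points
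of $f$, then
$$G(z)=\frac{z}{z-w_1}+\frac{z}{z-w_2}+H(z),\qquad
H(z)=\sum_{m=1}^\infty b_mz^m,$$
where $H$ is holomorphic in~$\U$. For $|z|\geq r_0$, the sum of the first two
terms is $2$ plus a series in negative powers of~$z$. So Parseval's identity
gives $\sum|b_m|^2s^{2m}\leq I-4$. By the Cauchy--Schwarz inequality,
$$|H(z)|^2\leq38.2\,\frac{r_0}{1-r_0}<1\quad\text{for }|z|=r_0 .$$
On the same circle $\Rea(z/(z-w_j))>1/2$, and hence $\Rea G>0$. So $G$ has index
$0$ on this circle, which means that $f'$ has exactly one zero in
$|z|\leq r_0$. By Corollary~\ref{count} it has at least two zeros in~$\U$.

It remains to prove~\eqref{I}. By Lemma~\ref{words}, the branch of $\tau$ can be
chosen so that
$$T=ABABA=\begin{pmatrix}5&6\\4&5\end{pmatrix}.$$
Then we may take
$$\tau=\beta\tanh(S/2),\qquad\beta=\sqrt{3/2},\qquad e^{\ell/2}=5+2\sqrt6 .$$
From \eqref{S} and \eqref{table} we obtain $|S_\theta-\kappa|<0.291\,\kappa$ and
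$|\alpha-\pi/2|<0.408$ for $|z|=s$. So on this circle
\begin{equation}\label{slope}
|\cos\alpha|<0.4,\qquad
|S_\theta|^2\leq\frac{\pi\sin\alpha}{W}\cdot\frac{x_\theta}{\sqrt{1-0.291^2}}
\leq0.894\,x_\theta\sin\alpha .
\end{equation}

We use the classical identities for the theta constant $\vartheta_2$,
$$\frac{\Lambda'(\tau)}{\Lambda(\tau)-1}=-i\pi\vartheta_2^4(\tau),\qquad
\vartheta_2^8(\tau)=\frac{48}{\pi^4}\sum_{c,d}\frac{1}{(c\tau+d)^4}.$$
Here and below the sum is over all $(c,d)\in\Z^2$ with $c$ odd. Put
$$v_{c,d}=2d^2-3c^2,\qquad x_{c,d}=\log\left|\frac{d+c\beta}{d-c\beta}\right| .$$
Then
$$\frac{|d\tau/dS|}{|c\tau+d|^2}
=\frac{2\beta}{\left|(d+c\beta)e^{S/2}+(d-c\beta)e^{-S/2}\right|^2}
=\frac{\sqrt6}{|v_{c,d}|\left(\cosh(x+x_{c,d})\pm\cos\alpha\right)},$$
where the sign is that of~$v_{c,d}$. Since
$|G|=\pi|\vartheta_2(\tau)|^4\,|d\tau/dS|\,|S_\theta|$, it follows from
\eqref{slope} that
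\begin{equation}\label{point}
|G|^2\leq0.894\cdot\frac{288}{\pi^2}\,x_\theta
\sum_{c,d}\frac{k(x+x_{c,d})}{v_{c,d}^2},\qquad
k(x)=\max_{0\leq t\leq0.4}\frac{\sqrt{1-t^2}}{(\cosh x-t)^2}.
\end{equation}

The substitution $(c,d)\mapsto(c,d)T=(5c+4d,6c+5d)$ preserves the parity of
$c$, and it multiplies $d\pm c\beta$ by $5\pm2\sqrt6$. So it preserves $v_{c,d}$
and adds $\ell$ to~$x_{c,d}$. As $z$ goes once around the circle, $x$ increases
by~$\ell$. Integrating \eqref{point} and summing first over each orbit of the
substitution, we obtain
\begin{equation}\label{unfold}
I\leq0.894\cdot\frac{144}{\pi^3}\,\Sigma\int_{-\infty}^\infty k(x)\,dx,
\end{equation}
where $\Sigma$ is the sum of $v_{c,d}^{-2}$ over the orbits.

To estimate $\Sigma$, note that
$$(c,d)\mapsto(d+c\beta)(\sqrt6-2)=(3c-2d)+(d-c)\sqrt6$$
is a bijection of $\Z^2$ onto $\Z[\sqrt6]$. The image of $(c,d)$ has norm
$-v_{c,d}$, which is odd exactly when $c$ is odd. The units of $\Z[\sqrt6]$ are
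$\pm(5+2\sqrt6)^n$. So each principal ideal of odd norm corresponds to two
orbits. The zeta function of $\Q(\sqrt6)$ is $\zeta(\cdot)L(\cdot,\chi)$, where
the character $\chi$ modulo $24$ equals $1$ at $\pm1,\pm5$ and $-1$ at
$\pm7,\pm11$. We have
$$L(2,\chi)=\left(\frac{\pi}{24}\right)^2
\sum_{j=1,5,7,11}\frac{\chi(j)}{\sin^2(j\pi/24)}=\frac{\pi^2}{4\sqrt6}.$$
Omitting the Euler factor at $2$, we find that
\begin{equation}\label{Sigma}
\Sigma\leq2\cdot\frac{\pi^2}{8}\cdot L(2,\chi)=\frac{\pi^4}{16\sqrt6}.
\end{equation}

Finally we estimate the integral of~$k$. If $\cosh x\leq4.6$, the maximum
defining $k(x)$ is attained at $t=0.4$, since the logarithmic derivative
$2/(\cosh x-t)-t/(1-t^2)$ is non-negative for $0\leq t\leq0.4$. For the other
values of $x$ we use $k(x)\leq(\cosh x-0.4)^{-2}$. Let
$\gamma=\arccos(-0.4)$. Differentiating the formula
$\int_\R(\cosh x+\cos\gamma)^{-1}dx=2\gamma/\sin\gamma$ with respect to $\gamma$
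gives
$$\int_{-\infty}^\infty\frac{\sin\gamma\,dx}{(\cosh x+\cos\gamma)^2}
=\frac{2(\sin\gamma-\gamma\cos\gamma)}{\sin^2\gamma}<4.071 .$$
The integral of $k$ exceeds this by at most
$$(1-\sin\gamma)\left(\frac{4.6}{4.2}\right)^2
\int_{\cosh x\geq4.6}\frac{dx}{\cosh^2x}<0.005 .$$
Hence $\int_\R k<4.08$. With \eqref{unfold} and \eqref{Sigma} this yields
$$I\leq\frac{9\pi}{\sqrt6}\cdot0.894\cdot4.08=42.10\ldots,$$
which proves~\eqref{I}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof1}

Let $f$ be any function which is extremal in $F_2$, and put $r=\rho(f)=A_2$.
Then $r\leq\mu<r_0$. Replacing $f$ by $1-f$ if necessary, we assume that
$N_0>N_1$. By Corollary~\ref{count}, the pair $(N_0,N_1)$ is one of the five
types in Lemma~\ref{words}.

The type $(3,2)$ is excluded by Corollary~\ref{inside} and
Lemma~\ref{outside}. Suppose that the type is $(4,3)$. Let $K$ be the union of
the segments from $0$ to the zeros and $1$-points of~$f$. By Lemma~A with $n=7$,
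the region $\U\setminus K$ is conformally equivalent to a ring $r'<|z|<1$ with
$r'<0.021$. Then \eqref{trace} gives a curve of type $(4,3)$ with trace less
than~$13$, contrary to Lemma~\ref{words}.

Thus $N_1=1$, and Lemma~\ref{bound} applies. Since $q$ has no pole at $0$, all
zeros and $1$-points of $f$ are among $a_1,\ldots,a_n$, and all $t_j$ are
positive. We have $\sum t_j=1$ and $\sum m_j=N_0+1\geq3$. So $t_j/m_j\leq1/3$ for
some~$j$, and for this $j$ we obtain from \eqref{values} that
$$\Rea E(a_j)\leq\log\frac{1400}{r}.$$
Now \eqref{herglotz} shows that for $|z|=r$
$$\left|\frac{z\Phi'(z)}{\Phi(z)}\right|\leq
\frac{2y(1+y)}{(1-y)^3}\log\frac{1400}{r},\qquad y=\frac{5r}{4}.$$
The right side increases with $r$ on $(0,r_0]$, and it is less than $0.8$ for
$r=r_0$. Consequently
$$\frac{\partial}{\partial\theta}\arg\left(z\Phi(z)\right)
=1+\Rea\frac{z\Phi'(z)}{\Phi(z)}>0,\qquad z=re^{i\theta}.$$
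As $\Phi$ has no zeros, the total increase of this argument is $2\pi$. Hence
$z\Phi(z)$ is positive at exactly one point of the circle $|z|=r$. By
\eqref{values} it is positive at every zero of~$f$. So $f^{-1}(0)$ consists of
one point, and so does $f^{-1}(1)$.

Theorem~A now shows that $r=\mu$ and $f(z)=h(e^{i\theta}z)$ for some
$\theta\in\R$. The equality $A_4=A_2$ is part of Goldberg's theorem. \qed

\section{Proof of Theorem \ref{three}}\label{proof2}

The statement is invariant under automorphisms of $\U$, so we may assume that
$b=0$. Let $f$ be any function which is extremal in $\G$, and put $r=\rho(f)$.
It is enough to show that $f$ has a double zero. Indeed, we can then move the
zero and the $1$-point to $-t$ and $t$ by an automorphism, where
$r=2t/(1+t^2)$ and $0<t\leq\mu$ by \eqref{upper}. Theorem~A gives $t=\mu$ and
$f=h\circ\phi$ with an automorphism~$\phi$.

Suppose that $f$ has two simple zeros. By Lemma~\ref{bound}, both lie on the
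circle $|z|=r$, and $t_1,t_2>0$. After a rotation we have
$$a_1=re^{i\varphi},\qquad a_2=re^{-i\varphi},\qquad0<\varphi\leq\pi/2 .$$
By \eqref{values}, $\Phi(a_j)=t_j/a_j$. The residues of $q$ and $f'/(f(1-f))$ at
$0$ are $-(1-r^2)(t_1/a_1+t_2/a_2)$ and~$-1$. Therefore
\begin{equation}\label{sum}
\Phi(0)=(1-r^2)\left(\Phi(a_1)+\Phi(a_2)\right).
\end{equation}

Put $E_j=E(a_j)-E(0)$ and
$$D=\frac{r^2}{a_1-a_2}\left(\frac{E_1}{a_1}-\frac{E_2}{a_2}\right)
=\frac{E_1-E_2}{2i}\cot\varphi-\frac{E_1+E_2}{2}.$$
This is $r^2$ times the second divided difference of $E$ at $0,a_1,a_2$. So
$|D|\leq\frac12r^2\max_{|z|\leq r}|E''(z)|$. One of the $t_j$ is at most $1/2$,
and for this $j$ we have $\Rea E(a_j)\leq\log(2100/r)$. The resulting bounds in
\eqref{herglotz} increase with $r$ on $(0,r_1]$. Evaluating them at $r_1=0.051$,
we obtain
\begin{equation}\label{small}
|E_1|<2,\qquad|E_2|<2,\qquad|D|<1/8 .
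\end{equation}

We now compute $D$ in another way. Let $p=\Phi(a_1)/(\Phi(a_1)+\Phi(a_2))$.
By \eqref{sum} and \eqref{small},
$$E_1=\log\frac{p}{1-r^2},\qquad E_2=\log\frac{1-p}{1-r^2},$$
where the logarithms have their principal values and neither $p$ nor $1-p$ is
negative. Since $p/(1-p)=(t_1/t_2)e^{-2i\varphi}$, it follows that
$\varphi<\pi/2$ and $\Ima p<0$. The angles at $0$ and $1$ of the triangle with
vertices $0,1,p$ have the sum $2\varphi$. We write them as $\varphi-\psi$ and
$\varphi+\psi$, with $|\psi|<\varphi$. By the law of sines,
$$p=\frac{\sin(\varphi+\psi)}{\sin2\varphi}\,e^{i(\psi-\varphi)},\qquad
1-p=\frac{\sin(\varphi-\psi)}{\sin2\varphi}\,e^{i(\psi+\varphi)}.$$
Substituting this into the formula for $D$, we find that
\begin{align*}
\Ima D&=-\cot\varphi\,\artanh(\tan\psi\cot\varphi)-\psi,\\
\Rea D&=-\varphi\cot\varphi+\log(2\cos\varphi)
-\frac12\log\left(1-\frac{\sin^2\psi}{\sin^2\varphi}\right)+\log(1-r^2).
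\end{align*}
The first equation and \eqref{small} give
$$\frac18>|\Ima D|\geq|\psi|(\cot^2\varphi+1)\geq\frac{|\sin\psi|}{\sin\varphi}.$$
We also have $\log\cos\varphi\leq\cos\varphi-1\leq\varphi\cot\varphi-1$. So the
second equation gives
$$\Rea D\leq\log2-1+\frac12\log\frac{64}{63}<-0.29 .$$
This contradicts \eqref{small} and completes the proof. \qed

\end{document}
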